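\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\title{Decomposing pseudo-random hypergraphs into tight Hamilton cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\whp}{\textbf{whp}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ov}{\overline}

\begin{document}
\maketitle

\begin{abstract}
A tight Hamilton cycle in a $k$-uniform hypergraph consists of all sets of $k$ consecutive vertices in some cyclic ordering of the vertex set. Frieze, Krivelevich and Loh showed that most edges of a pseudo-random 3-uniform hypergraph can be packed into such cycles. We show that no edge needs to be left over. For every $k\ge3$, a pseudo-random $k$-uniform hypergraph with $n$ vertices and density $p\ge C(\log n/n)^{1/k}$ decomposes into tight Hamilton cycles if and only if it is regular and its degree is divisible by $k$. For fixed $k$ and large $n$, this proves the conjecture of Bailey and Stevens on complete hypergraphs, and the wreath conjecture of Baranyai and Katona. We also deduce that in the same range of $p$, with $p$ bounded away from 1, the random $k$-uniform hypergraph typically has $\lfloor\delta/k\rfloor$ edge-disjoint tight Hamilton cycles, where $\delta$ is its minimum degree.
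\end{abstract}

\section{Introduction}

Walecki's theorem says that a complete graph of odd order is an edge-disjoint union of Hamilton cycles. Packing problems of this kind are now well understood for many other graphs. For example, the random graph $G_{n,p}$ typically has $\lfloor\delta/2\rfloor$ edge-disjoint Hamilton cycles, as many as its minimum degree $\delta$ permits; see \cite{KKO,KS,KO}.

Much less is known for $k$-uniform hypergraphs, or \emph{$k$-graphs}. A \emph{tight cycle} has a cyclic ordering of its vertices, and its edges are the sets of $k$ consecutive vertices. It is a \emph{Hamilton} cycle if it contains every vertex of the host. Each vertex lies in $k$ edges of such a cycle, so a $k$-graph which decomposes into tight Hamilton cycles must be regular, with degree divisible by $k$. For the complete $k$-graph $K_n^{(k)}$ this condition reads $n\mid\binom nk$, and Bailey and Stevens \cite{BS} conjectured that it is sufficient. An older conjecture of Baranyai and Katona \cite{Bar,Kat} asserts that $K_n^{(k)}$ always decomposes into \emph{wreaths}. Here a wreath consists of those edges of a tight Hamilton cycle which start at every $g$-th vertex, where $g=\gcd(n,k)$. The survey \cite{GKO} discusses both problems.

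The general results on tight Hamilton cycles have so far been approximate. After Frieze and Krivelevich \cite{FK} had treated looser cycles, Frieze, Krivelevich and Loh \cite{FKL} considered 3-graphs of density $p$ whose local statistics are within a factor $1\pm\epsilon$ of their random values. Assuming $4\mid n$ and $\epsilon^{45}np^{16}\gg\log^{21}n$, they packed all but an $\epsilon^{1/15}$-fraction of the edges into tight Hamilton cycles. Bal and Frieze \cite{BF} extended this to $k$-graphs. Further approximate decompositions were found by Ehard and Joos \cite{EJ} for quasirandom hypergraphs, and by Joos, K\"uhn and Sch\"ulke \cite{JKS} for dense, nearly regular hypergraphs under a much weaker hypothesis. Exact decompositions are known for related structures. These include Berge Hamilton cycles \cite{KO-Berge}, short tight cycles and Euler tours \cite{GJKO,LPS}, and perfect matchings, for which Cheng, Glock and Lane \cite{CGL} recently proved a minimum codegree version of Baranyai's theorem \cite{Bar}.

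\subsection{New results}

We use a weak form of the pseudo-randomness condition from \cite{FKL}. Call a set of $k-1$ vertices a \emph{face}. For a face $S$, let $N(S)$ be the set of vertices $x$ such that $S\cup\{x\}$ is an edge. For a family $\cA$ of faces, let $N(\cA)=\bigcap_{S\in\cA}N(S)$.

\begin{definition}
An $n$-vertex $k$-graph is \textbf{$(\epsilon,p)$-uniform} if $|N(\cA)|=(1\pm\epsilon)np^{|\cA|}$ for every family $\cA$ of faces with $1\le|\cA|\le k$.
\end{definition}

For $k=3$ this concerns at most three pairs of vertices, so it follows from the condition of the same name in \cite{FKL}. Our main result says that for these hypergraphs, the degrees are the only obstruction to a decomposition.

\begin{theorem}\label{thm:main}
For every $k\ge3$ there are $\epsilon_0,C>0$ such that the following holds for large $n$. Let $H$ be an $(\epsilon_0,p)$-uniform $k$-graph on $n$ vertices, with $np^k\ge C\log n$. If all vertex degrees of $H$ equal the same multiple of $k$, then the edges of $H$ can be partitioned into tight Hamilton cycles.
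\end{theorem}

\begin{corollary}\label{cor:complete}
Let $k\ge3$ be fixed and let $n$ be sufficiently large. Then $K_n^{(k)}$ decomposes into wreaths. It decomposes into tight Hamilton cycles if and only if $n\mid\binom nk$.
\end{corollary}

When $H$ is not regular, some edges must remain uncovered. The next result sharpens the main theorem of \cite{FKL}. It has no divisibility condition, allows smaller $p$, and replaces $\epsilon^{1/15}$ by $O(\epsilon)$.

\begin{theorem}\label{thm:approx}
For every $k\ge3$ there are $C,K>0$ such that the following holds for large $n$. If $\epsilon\ge1/n$ and $np^k\ge C\log n$, then every $(\epsilon,p)$-uniform $k$-graph on $n$ vertices has edge-disjoint tight Hamilton cycles which miss at most a $K\epsilon$-fraction of its edges.
\end{theorem}

Let $H_{n,p;k}$ be the random $k$-graph in which each $k$-set is an edge independently with probability $p$. For this model we find the exact size of the largest packing. As usual, \whp\ means with probability tending to 1.

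\begin{theorem}\label{thm:random}
For every $k\ge3$ there is $C>0$ such that if $np^k\ge C\log n$ and $p$ is bounded away from $1$, then \whp\ $H_{n,p;k}$ has $\lfloor\delta/k\rfloor$ edge-disjoint tight Hamilton cycles, where $\delta$ is its minimum vertex degree.
\end{theorem}

\noindent\textbf{Remark.}\, The linear dependence on $\epsilon$ in Theorem \ref{thm:approx} cannot be improved. Take $H_{n,p;k}$ with $\epsilon^2np^k\gg\log n$, and delete each edge through one fixed vertex with probability $\epsilon/(2k)$. The result is $(\epsilon,p)$-uniform \whp, and that vertex forces every packing to miss an $\Omega(\epsilon)$-fraction of the edges.

\subsection{Proof overview and organization}

Suppose that all degrees equal $kT$, and think of the $T$ desired cycles as colors. We reserve a sparse random set $X$ of edges, and for each color $c$ a small random set $Y_c$ of vertices. Next we build an absorber, which contains one short walk of each color. Outside these structures, a hypergraph matching theorem covers most edges with colored paths. Using the reserves, we pick up what remains and close each color into a single closed walk.

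Two defects are left: some edges of $X$ are unused, and color $c$ misses part of $Y_c$. The absorber first takes in the unused edges, without regard to which color visits which vertex. Regularity then forces each vertex to be visited exactly $T$ times in total. Finally, the absorber moves visits from one color to another, separately for each vertex, until every color visits every vertex once.

Several ideas come from earlier work. Building one absorber for all divisible subgraphs of a reserve is the method of refined absorption of Delcourt and Postle \cite{DP}. Working with a sparse generating set modulo an integer is borrowed from Keevash \cite{Kee}. Our cones are an instance of the extension operator of \cite{GKLO}, and our corrections to edge weights are in the spirit of the regularity boosting in that paper. Closed trails serve as intermediate objects in \cite{LPS}, and random walks are used for fractional decompositions in \cite{JK}. The basic step of inserting a vertex into a tight path goes back to R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, and we organize these insertions with Montgomery's template \cite{Mon}. The main new ingredients are the generating set of Lemma \ref{lem:generate}, and the two gadgets of Section \ref{sec:absorber} which let closed trails and single vertices move between colors.

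Section \ref{sec:tools} lists our tools, and Section \ref{sec:embed} shows how to embed many small pieces disjointly. We construct the absorber in Section \ref{sec:absorb} and prove Theorem \ref{thm:main} in Section \ref{sec:decomp}. Section \ref{sec:irregular} treats irregular hypergraphs.

\subsection{Notation and conventions}

The vertex set is $V=\{1,\dots,n\}$, and we identify a hypergraph with its edge set. We write $S+x$ for $S\cup\{x\}$ and $S-x$ for $S\setminus\{x\}$. A \emph{tuple} is an ordered face, and $\ov S$ denotes the reverse of a sequence $S$.

A \emph{walk} is a sequence of at least $k$ vertices in which any $k$ consecutive terms form an edge. Its \emph{ends} are its first and last $k-1$ terms, and it runs from the first end to the last. Walks are concatenated by identifying an end of one with an end of the next. A \emph{path} is a walk with distinct vertices. A \emph{closed trail} is a cyclic walk with distinct edges. Each occurrence of a vertex in a closed trail lies in exactly $k$ of its edges. A $k$-graph is \emph{divisible} if all its vertex degrees are multiples of $k$.

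Constants implicit in $O$, $\Omega$, $\Theta$ depend only on $k$, unless a subscript says otherwise. Put $d=n^{k-1}p/(k-1)!$. In an $(\epsilon,p)$-uniform $k$-graph with $\epsilon\ge1/n$, summing over faces shows that
\begin{equation}\label{eq:degrees}
\deg(v)=(1+O(\epsilon))d\qquad\text{and}\qquad\deg(u,v)=(1+O(\epsilon))\frac{(k-1)d}{n},
\end{equation}
where $\deg(u,v)$ counts the edges through two distinct vertices.

In Sections \ref{sec:embed}--\ref{sec:decomp} we choose $\rho$ small in terms of $k$, then $\eta$ small in terms of $\rho$ with $1/\eta$ an integer, then $C$ large, and finally $n$ large. There $H$ is as in Theorem \ref{thm:main} with $\epsilon_0=\rho$, its degree is $kT$, and the \emph{colors} are $1,\dots,T$. Thus $T=\Theta(n^{k-1}p)$ and $np\ge n^{2/3}$.

A $k$-graph is \emph{$\gamma$-bounded} if each face lies in at most $\gamma np$ of its edges. Each set of $j\le k-1$ vertices then lies in $O(\gamma n^{k-j}p)$ edges. A family $(U_c)$ of vertex sets, one per color, is \emph{$\gamma$-bounded} if $|U_c\cap N|\le\gamma|N|$ for every $c$, whenever $N=V$ or $N=N(S)$ for a face $S$.

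\section{Probabilistic tools}\label{sec:tools}

We use Chernoff's bound in the following standard form.

\begin{fact}
If $Z$ is a sum of independent random variables with values in $[0,1]$, and $Z$ has mean $\mu$, then $\mathbb P[|Z-\mu|>t]\le2\exp(-t^2/(2\mu+t))$.
\end{fact}

The next statement is a special case of the weighted form, given in \cite[Section 3]{JKS}, of a theorem of Ehard, Glock and Joos \cite[Theorem 1.2]{EGJ}. Repeated edges are harmless, since one can add a private vertex to every edge.

\begin{fact}\label{fact:nibble}
Fix $r\ge2$ and $K\ge1$, and let $n\to\infty$. Consider an $r$-uniform multi-hypergraph with at most $n^K$ edges, each with a weight in $[n^{-K},1]$. Suppose that the edges through any vertex have total weight at most $1$, and those through any two vertices have total weight at most $n^{-1/2}$. Then, given at most $n^K$ sets of edges, each of weight at least $n^{1/2}$, there is a matching which meets each of these sets in $1+o(1)$ times as many edges as its weight.
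\end{fact}

Montgomery's template \cite{Mon} is stated as follows in \cite[Lemma 4.2]{MPS}.

\begin{fact}\label{fact:template}
For all large $m$ there is a bipartite graph of maximum degree at most $100$, with classes $I$ and $J_1\cup J_2$ of sizes $|I|=3m$ and $|J_1|=|J_2|=2m$, such that for every $m$-subset $J\subset J_2$ there is a perfect matching between $I$ and $J_1\cup J$.
\end{fact}

All our greedy constructions rest on one lemma.

\begin{lemma}\label{lem:greedy}
Let $\mu_1,\dots,\mu_m$ be probability distributions on disjoint finite sets, and let $0<\beta\le1$. Let $\cW$ be a set of \emph{tests}, which are functions from the union of these sets to $[0,K]$. Give each test $w$ a \emph{budget} $b_w\ge\max\{\sum_i\mathbb E_{\mu_i}w,\ K\log(2|\cW|)\}$. Call a sequence $x_1,\dots,x_i$ \emph{safe} if $\sum_jw(x_j)\le3b_w/\beta$ for all $w$. Suppose that after any safe sequence of $i-1$ admissible choices, the admissible choices for $x_i$ have $\mu_i$-measure at least $\beta$. Then there is a safe sequence of $m$ admissible choices.
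\end{lemma}

\begin{proof}
Sample each $x_i$ from $\mu_i$ conditioned on being admissible, and stop if the sequence becomes unsafe. Since $e^y\le1+2y$ on $[0,1]$, the conditional expectation of $e^{w(x_i)/K}$ is at most $\exp(2\mathbb E_{\mu_i}w/(\beta K))$. By Markov's inequality, the sum for $w$ exceeds $3b_w/\beta$ with probability at most $e^{-b_w/(\beta K)}\le1/(2|\cW|)$.
\end{proof}

We will always have $K=O(1)$, $|\cW|=n^{O(1)}$ and $b_w\ge\eta np^k/2$, so the logarithmic lower bound on the budgets is automatic.

\section{Embedding small pieces}\label{sec:embed}

We need three kinds of \emph{pieces} in $H$.
\begin{itemize}
\item A \emph{connector} from a tuple $S$ to a disjoint tuple $S'$ is a path $Sx_1\dots x_{k+1}S'$.
\item A \emph{spoke} at a vertex $v$ is an edge containing $v$.
\item A \emph{core} of order $h$ at $v$, where $0\le h\le99$, consists of disjoint tuples $A,B,A_1,B_1,\dots,A_h,B_h$ avoiding $v$, such that $AvB$ and all $AB_j$, $A_jB$, $A_jB_j$ are paths. Its edges are the edges of these paths.
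\end{itemize}
A \emph{request} prescribes the kind of piece, its ends $S,S'$ or its root $v$, and a possibly empty set of at most 100 colors. A piece as prescribed is a \emph{realization}, and its vertices outside $S\cup S'$, or other than $v$, are \emph{new}. A family of requests is \emph{$\gamma$-sparse} if:
\begin{itemize}
\item each face is an end of at most $\gamma np$ requests, and each vertex is the root of at most $\gamma T$;
\item each color belongs to at most $\gamma n$ requests, and no face is an end of two requests which share a color.
\end{itemize}

\begin{lemma}\label{lem:marginals}
Choose a uniformly random realization of a request.
\begin{description}
\item[(i)] It has an edge in a given $\gamma$-bounded $k$-graph with probability $O(\gamma)$.
\item[(ii)] The expected number of its new vertices in a set $U$ is $O(|U|/n)$ for a spoke or core. For a connector from $S$ to $S'$, it is $O\big(\frac{|U|}n+\frac{|U\cap N(S)|+|U\cap N(S')|}{np}\big)$.
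\item[(iii)] If this is done for all requests in a $\gamma$-sparse family, then the expected number of realizations containing a given edge is $O(\gamma)$.
\end{description}
\end{lemma}

\begin{proof}
A \emph{branch} of length $j$ from a face $S_0$ is a sequence $S_0,x_1,S_1,\dots,S_{j-1},x_j$, in which the $x_i$ are distinct vertices outside $S_0$, each $x_i$ lies in $N(S_{i-1})$, and $S_i=S_{i-1}-u+x_i$ for some $u\in S_{i-1}$. Its last edge is $S_{j-1}+x_j$, and its \emph{weight} is $(np)^{-j}$. For $j=O(1)$ we have three estimates.
\begin{description}
\item[(a)] The branches from $S_0$ with last edge in a given $\gamma$-bounded $k$-graph have total weight $O(\gamma)$. Indeed, there are at most $\gamma np$ choices for $x_j$, and $O(np)$ for each earlier step.
\item[(b)] If $j\ge2$, the branches from $S_0$ with a given last vertex $y$ have total weight $O(1/n)$. Indeed, $x_{j-1}$ must be a common neighbor of the distinct faces $S_{j-2}$ and $S_{j-2}-u+y$ for some $u\in S_{j-2}$, which leaves $O(np^2)$ choices.
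\item[(c)] The branches from all faces with a given last edge have total weight $O(1/(np))$. Indeed, working backwards, each of the $j-1$ deleted vertices has $O(np)$ choices.
\end{description}

If we choose the new vertices of a piece one at a time, then a vertex which completes $s\le k$ edges has $\Theta(np^s)$ choices, whatever was chosen before. So, if no vertex completes more than $k$ edges, a given outcome for an initial segment of the order has probability $O(n^{-i}p^{-s})$ in a uniformly random realization, where the segment has $i$ vertices and completes $s$ edges.

For a connector, apply this to the order $x_1,\dots,x_{k+1}$ and to its reverse. In each order, the first $k$ vertices form a branch, from $S$ or from $S'$. No edge contains both $x_1$ and $x_{k+1}$, so these two branches contain all edges and new vertices.

For a core, write $A=(a_1,\dots,a_{k-1})$ and $S_0=\{a_2,\dots,a_{k-1},v\}$. Always fill the tuples $A_j$ from right to left, and $B,B_j$ from left to right. Choose $S_0$ first, and continue in one of the orders
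\[
a_1,\ B_j,\ A_j,\ B\qquad\text{or}\qquad B,\ A_j,\ a_1,\ B_j,
\]
followed by the remaining pairs $B_i,A_i$. (If $h=0$, omit $A_j$ and $B_j$.) No vertex completes more than two edges. The segments $a_1,B_j,A_j$ and $B,A_j$ are branches from $S_0$, and as $j$ varies they contain all edges of the core. A spoke is just a branch of length one from a face $S_0\ni v$.

Consequently, each edge of the random piece is the last edge of a branch, and each new vertex is the last vertex of a branch or lies in $S_0$. Any given outcome for this branch has probability $O(1)$ times its weight for a connector, and $O(n^{2-k})$ times its weight for a core or spoke. There are $O(n^{k-2})$ faces through $v$, so (i) follows from (a).

Part (ii) follows from (b), except for the first steps. For a connector these give the terms involving $N(S)$ and $N(S')$. For a core or spoke, a given $y\ne v$ lies in $S_0$ with probability $O(1/n)$, and is the first step with probability $O(n^{2-k}\deg(v,y)/(np))=O(1/n)$. Finally, in a $\gamma$-sparse family the branches from any one face are counted with total coefficient $O(\gamma np+\gamma Tn^{2-k})=O(\gamma np)$. Hence (iii) follows from (c).
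\end{proof}

\begin{lemma}\label{lem:embed}
There is $\kappa=\kappa(k)>0$ such that the following holds when $\eta\le\gamma\le\kappa\beta^2$. Let $G$ and $(U_c)$ be $\gamma$-bounded. Take a $\gamma$-sparse family of requests, and suppose that at least a $\beta$-fraction of the realizations of each request are \emph{allowed}. Then we can choose allowed realizations which are edge-disjoint from each other and from $G$, so that for each color $c$ the sets of new vertices of the requests with color $c$ are disjoint from each other and from $U_c$. Moreover, adding these edges to $G$ and these vertices to $U_c$ leaves $G$ and $(U_c)$ $O(\gamma/\beta)$-bounded.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:greedy} with uniform distributions and with $\beta/2$ in place of $\beta$. For each face, one test counts the edges containing it. By Lemma \ref{lem:marginals}(iii), it can have budget $O(\gamma np)$. For each color $c$ and each set $N$ of the form $V$ or $N(S)$, another test counts the new vertices in $N$, if the request has color $c$. By Lemma \ref{lem:marginals}(ii), it can have budget $O(\gamma|N|)$. Here we use that $|N(S)\cap N(S')|=O(np^2)$ for $S'\ne S$, and that at most one request with color $c$ has the end $S$.

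While the sequence is safe, everything used or forbidden is $O(\gamma/\beta)$-bounded. By parts (i) and (ii) of Lemma \ref{lem:marginals}, the next random realization meets it with probability $O(\gamma/\beta)\le\beta/2$.
\end{proof}

\begin{lemma}\label{lem:color}
Take a family of vertex sets of size $O(1)$, with repetitions permitted, such that each vertex is in at most $\gamma T$ of them. Suppose that each set has at least $\beta T$ allowed colors, that $\gamma\ge\eta$, and that $\gamma/\beta$ is sufficiently small in terms of $k$. Then the sets can be given allowed colors so that sets of the same color are disjoint, and the unions of the color classes form an $O(\gamma/\beta)$-bounded family.
\end{lemma}

\begin{proof}
Each set meets $O(\gamma T)$ others, so at least $\beta T/2$ colors are always admissible for it. Apply Lemma \ref{lem:greedy} with uniformly random colors. The expected number of vertices of a set $N$ which receive color $c$ is at most $\gamma|N|$, and we use this as the budget when $N=V$ or $N=N(S)$.
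\end{proof}

\section{Absorbing edges and vertices}\label{sec:absorb}

We first fix the reserves. Put each edge of $H$ into $X$ with probability $\rho$, and each vertex into each $Y_c$ with probability $2\rho$, all independently. Write $N_X$ for neighborhoods in $X$. By Chernoff's bound and $np^k\ge C\log n$, we can fix an outcome with the following properties.
\begin{description}
\item[(R1)] For every family $\cA$ of at most $k$ faces, every $S\in\cA$ and every color $c$,
\[
|N(\cA)\cap N_X(S)|\le2\rho np^{|\cA|}\qquad\text{and}\qquad|N_X(\cA)\cap Y_c|\ge\rho^{k+1}np^{|\cA|}.
\]
In particular, $X$ is $2\rho$-bounded.
\item[(R2)] The family $(Y_c)$ is $3\rho$-bounded, $|Y_c|\ge\rho n$ for all $c$, and every $k$-set is contained in at least $\rho^kT$ of the $Y_c$.
\item[(R3)] Each vertex $v$ is in at least $\max\{\rho T,\deg_X(v)/k\}$ and at most $3\rho T$ of the $Y_c$.
\end{description}

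\subsection{Generating divisible subgraphs by short cycles}

In this subsection, a \emph{short cycle} is a tight cycle on $k+1$ or $k+2$ vertices in the complete $k$-graph on $V$. Its edges need not belong to $H$.

\begin{lemma}\label{lem:block}
Let $Q$ be a $\mathbb Z_k$-module, and let $W\subset V$ have at least $k+2$ vertices. Suppose that a map $\phi$ from the $k$-subsets of $W$ to $Q$ sums to zero over every short cycle in $W$. Then there is $g:W\to Q$ with $\phi(f)=\sum_{v\in f}g(v)$ for all $f$.
\end{lemma}

\begin{proof}
Take distinct vertices $a,b,a',b'$, and a sequence $R$ of $k-2$ further vertices. The edges of a tight cycle on these $k+2$ vertices are the complements of its consecutive pairs. The cyclic orders $(a,b,R,b',a')$ and $(a,b',\ov R,b,a')$ have the same consecutive pairs, except that $ab,a'b'$ are replaced by $ab',a'b$. Subtracting the two relations gives
\[
\phi(R+b+a)-\phi(R+b+a')=\phi(R+b'+a)-\phi(R+b'+a').
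\]
By changing one vertex at a time, we see that $D(a,a')=\phi(S+a)-\phi(S+a')$ does not depend on the face $S\subset W\setminus\{a,a'\}$. Using a face which avoids three given vertices, we get $D(a,a')+D(a',a'')=D(a,a'')$. So $D(a,a')=g(a)-g(a')$ for some $g$. Now $\phi(f)-\sum_{v\in f}g(v)$ is unchanged when one vertex of $f$ is replaced, so it is a constant $q$. Summing over a cycle on $k+1$ vertices, in which every degree is $k$, gives $0=(k+1)q=q$.
\end{proof}

Let $f$ be any $k$-set. A \emph{cone on $f$} is a set of $k$ edges $\{f-u+x:u\in f\}\subset H$, where $x\notin f$. By uniformity there are $(1\pm\rho)np^k$ cones on $f$, and they are edge-disjoint. Say that $f$ \emph{leans on} an edge $e$ if some cone on $f$ contains $e$.

\begin{lemma}\label{lem:generate}
There is a multiset $\cC$ of short cycles with the following properties.
\begin{description}
\item[(i)] For every divisible $L\subset X$ there are $a_\Gamma\in\{0,\dots,k-1\}$ with $\mathbf 1_L\equiv\sum_{\Gamma\in\cC}a_\Gamma\mathbf 1_\Gamma\pmod k$.
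\item[(ii)] For every $e\in H$, only $O(\rho np^k)$ edges of $X$ and of the cycles in $\cC$ lean on $e$, counted with multiplicity.
\end{description}
\end{lemma}

\begin{proof}
Let the \emph{seeds} be the edges of $X$, together with the triples $\{a,\lfloor\frac{a+b}2\rfloor,b\}$ for $a,b\in V$ with $b-a\ge2$. Every pair of vertices lies in at least one and at most five of these triples, and so in $O(\rho n^{k-2}p)$ seeds. For each seed $I$, independently choose a uniformly random face $Z_I\subset V\setminus I$. We form two types of \emph{blocks}.
\begin{itemize}
\item For each $I\in X$, take the block $I\cup Z_I$.
\item For each pair $\{a,b\}$, list the seeds containing it in some fixed order. For consecutive seeds $I,I'$ with $Z_I\ne Z_{I'}$, take the block $\{a,b\}\cup Z_I\cup Z_{I'}$.
\end{itemize}
Every block has at least $k+2$ vertices, since $k\ge3$. Let $\cC$ contain, for each block, all short cycles inside it.

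To prove (i), let $Q$ be the free $\mathbb Z_k$-module on the $k$-sets modulo the span of $\cC$, and let $\phi(f)$ be the class of $f$. Lemma \ref{lem:block} applies to every block. Applied to the second type, it shows that
\[
D(a,b)=\phi(Z_I+a)-\phi(Z_I+b)
\]
is the same for all seeds $I$ containing $a$ and $b$. The triples give $D(a,b)=D(a,b')+D(b',b)$ for $b'=\lfloor\frac{a+b}2\rfloor$. Put $g(a)=\sum_{i<a}D(i+1,i)$. Induction on $|a-b|$ then gives $D(a,b)=g(a)-g(b)$ for all $a\ne b$.

Now let $I\in X$, and let $g_I$ be the function which Lemma \ref{lem:block} provides for $I\cup Z_I$. For $a,b\in I$ we have $g_I(a)-g_I(b)=D(a,b)$, so $g_I-g$ is constant on $I$. As $|I|=k$, it follows that $\phi(I)=\sum_{v\in I}g(v)$. For divisible $L\subset X$ we get $\sum_{I\in L}\phi(I)=\sum_v\deg_L(v)g(v)=0$, which is (i).

For (ii), a $k$-set leaning on $e$ has the form $S+y$, where $e=S+x$ and $y$ is a common neighbor of the $k-1$ faces $S-u+x$, $u\in S$. So there are $O(np^{k-1})$ such sets, and by (R1) only $O(\rho np^k)$ of them are in $X$.

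Fix a $k$-set $f$. Call $I$, or $\{a,b\}$, the fixed part of a block. For $0\le j\le k-1$, there are $O(\rho n^{k-j}p)$ blocks whose fixed part meets $f$ in $j$ vertices. Each of them contains the other $k-j$ vertices of $f$ with probability $O(n^{j-k})$. So, apart from the block $f\cup Z_f$ when $f\in X$, the expected number of blocks containing $f$ is $O(\rho p)$. The count in (ii) therefore has expectation $O(\rho np^k)$, and each block contributes $O(1)$ to it. Each block depends on at most two of the $Z_I$, and each $Z_I$ affects $O(1)$ blocks. Hence the blocks split into $O(1)$ classes of mutually independent ones. Chernoff's bound for each class and a union bound over $e$ finish the proof.
\end{proof}

Cones turn these congruences into decompositions. For \emph{every} ordering $f_1,\dots,f_k$ of $f$, a cone on $f$ is the edge set of the walk
\[
f_2\dots f_k\,x\,f_1\dots f_{k-1}.
\]
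This walk runs from $(f_2,\dots,f_k)$ to $(f_1,\dots,f_{k-1})$, so it undoes the step along $f$. Thus, if we take a cyclic walk in the complete $k$-graph and replace its edges by edge-disjoint cones on them, we obtain a closed trail in $H$ by going round backwards. In particular, each of the following is a closed trail:
\begin{description}
\item[(T1)] the union of edge-disjoint cones, one on each edge of a short cycle;
\item[(T2)] the union of any $k$ cones on the same $f$ (use the cyclic walk $f_1\dots f_k$).
\end{description}
So is the following, which is a tight cycle on $k+1$ vertices:
\begin{description}
\item[(T3)] an edge $e\in H$ together with a cone on $e$.
\end{description}

\begin{lemma}\label{lem:trails}
There are an $O(\rho)$-bounded $G_0\subset H\setminus X$ and a family $\cF$ of closed trails in $G_0\cup X$ with the following properties. Each trail has $O(1)$ edges, and each edge is in $O(1)$ trails. For every divisible $L\subset X$, some subfamily $\cF_L\subset\cF$ partitions $G_0\cup L$.
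\end{lemma}

\begin{proof}
Take $k$ copies of each cycle in $\cC$. We want one cone on each edge of each copy, and $k$ cones on each edge of $X$. Call these cones \emph{primary}. For each primary cone on a set $f$, we also want a group of $k$ \emph{secondary} cones on $f$.

If all these cones are chosen uniformly at random, then by Lemma \ref{lem:generate}(ii) a given edge is used $O(\rho)$ times in expectation. Apply Lemma \ref{lem:greedy} with $\beta=1/2$, calling a cone admissible if it avoids $X$ and the earlier cones. For each face, a test with budget $O(\rho np)$ counts the edges containing it. For each $k$-set $f$, a test with budget $O(\rho np^k)$ counts the edges on which $f$ leans. While the sequence is safe, these tests and (R1) show that only $O(\rho np^k)$ cones on any $f$ are inadmissible. We obtain edge-disjoint cones whose union $G_0$ is $O(\rho)$-bounded and avoids $X$.

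Put into $\cF$ the trail (T1) of each copy of each cycle. For each $e\in X$, put in the trail (T3) formed with one of the $k$ cones chosen for $e$. For each $f$, list its primary cones as $K_1,\dots,K_M$, with groups $\cG_1,\dots,\cG_M$, and set $\cG_0=\emptyset$. Put in all trails (T2) whose $k$ cones come from $\cG_{i-1}\cup\{K_i\}\cup\cG_i$ for some $i$. The bounds on $\cF$ are clear.

Given $L$, take $a_\Gamma$ from Lemma \ref{lem:generate}(i). Use the trail (T3) of each $e\in L$, and the trails (T1) of all but $a_\Gamma$ copies of each $\Gamma$. The number of primary cones on $f$ which remain unused is
\[
k\mathbf 1_X(f)-\mathbf 1_L(f)+\sum_\Gamma a_\Gamma\mathbf 1_\Gamma(f)\equiv0\pmod k.
\]
Let $r_i\in\{0,\dots,k-1\}$ be the number of unused cones among $K_1,\dots,K_i$, reduced modulo $k$. Then $r_0=r_M=0$. At step $i$, collect the $r_{i-1}$ cones left in $\cG_{i-1}$, the cone $K_i$ if it is unused, and $k-r_i$ cones of $\cG_i$. Their number is a multiple of $k$, so they split into trails (T2) from $\cF$. After step $M$, all cones on $f$ have been used.
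\end{proof}

\subsection{The absorber}\label{sec:absorber}

We can now reduce Theorem \ref{thm:main} to a problem in which the reserves need not be used up.

\begin{proposition}\label{prop:absorber}
There is an $O(\rho)$-bounded $G^*\subset H\setminus X$, and for each color $c$ there are a set $V_c\subset V\setminus Y_c$ and disjoint tuples $S_c,S_c'$ outside $V_c\cup Y_c$, with the following properties. Write $H'=H\setminus(G^*\cup X)$ and $t(v)=|\{c:v\in V_c\}|$.
\begin{description}
\item[(i)] The family $(V\setminus V_c)$ is $O(\rho)$-bounded. Every vertex has $t(v)=(1-O(\rho))T$ and $\deg_{H'}(v)=kt(v)+O(\eta T)$.
\item[(ii)] Each face occurs at most $\eta np$ times among the $S_c$ and $S_c'$.
\item[(iii)] Suppose that $P_1,\dots,P_T$ are edge-disjoint paths in $H'\cup X$ which cover $H'$. Suppose also that $P_c$ runs from $S_c'$ to $S_c$, and that its other vertices consist of all of $V_c$ and part of $Y_c$. Then $H$ decomposes into tight Hamilton cycles.
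\end{description}
\end{proposition}

\begin{proof}
We build the absorber from \emph{strands}. A strand has several states, each of which is a path, and all its states have the same ends.

\medskip\noindent\textbf{Step 1: strands for the trails.}\, For each $F\in\cF$, choose a tuple $Z_F$ disjoint from the vertices of $F$. Since $|\cF|=O(\rho n^kp)$, always taking a least used face ensures that each face is chosen $O(\rho np)$ times. Write $F$ as a cyclic sequence $v_1\dots v_s$. For each $i$, request a connector $R_i$ from $(v_i,\dots,v_{i+k-2})$ to $Z_F$, with no colors. Allow only those whose new vertices avoid $F$; by Lemma \ref{lem:marginals}(ii), these are most of them. The requests are $O(\rho)$-sparse, so Lemma \ref{lem:embed} gives edge-disjoint connectors which avoid $G_0\cup X$ and have an $O(\rho)$-bounded union.

The $i$-th strand of $F$ is the path $R_i$ when $F$ is \emph{off}, and the path $v_iR_{i+1}$ when $F$ is \emph{on}, with indices modulo $s$. These two paths have the same ends. When $F$ is off, its strands partition $\bigcup_iR_i$. When it is on, they partition $F\cup\bigcup_iR_i$. The \emph{span} of a strand is the set of vertices appearing in either state, and its \emph{inner} vertices are those in the span but not in the ends. The edges of these strands form an $O(\rho)$-bounded $k$-graph and each belongs to $O(1)$ strands, so every vertex is in $O(\rho T)$ spans.

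\medskip\noindent\textbf{Step 2: ports.}\, For a vertex $v$, let $m_v$ be the number of strands with $v$ as an inner vertex, plus the number of colors with $v\in Y_c$. Let $a_v$ count the strands which have $v$ as an inner vertex and actually visit it when exactly the trails of $\cF_\emptyset$ are on. Put
\[
q_v=m_v-a_v-\lfloor\deg_X(v)/k\rfloor.
\]
By (R3), we have $\rho T\le m_v=O(\rho T)$ and $0\le q_v\le m_v$.

Apply Lemma \ref{lem:color} to the spans of all strands, together with $3m_v-q_v$ copies of $\{v\}$ for every $v$. Allow the color $c$ for a set if the set avoids $Y_c$; by (R3), at least half of the colors are allowed. Let $U_c$ be the union of $Y_c$ and the sets of color $c$. The family $(U_c)$ is $O(\rho)$-bounded.

The $3m_v-q_v$ colors given to the copies of $\{v\}$ are the \emph{fixed ports} of $v$. The \emph{flexible ports} of $v$ are the $m_v$ colors $c$ for which $v\in Y_c$ or $v$ is an inner vertex of a strand of color $c$. All these ports are distinct.

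Take the graph of Fact \ref{fact:template} with $m=m_v$, and call the $3m_v$ elements of $I$ the \emph{tokens} of $v$. Identify $m_v$ elements of $J_2$ with the flexible ports. Identify $m_v-q_v$ further elements of $J_2$, and all of $J_1$, with the fixed ports. Delete the rest of $J_2$. The resulting graph has the following property.
\begin{quote}
$(*)$\quad For any $q_v$ flexible ports, the tokens of $v$ can be perfectly matched to these ports together with the fixed ports.
\end{quote}
Every token and every port has between 1 and 100 neighbors.

\medskip\noindent\textbf{Step 3: strands for the tokens.}\, For each token of $v$, with neighbors $c_0,\dots,c_h$, request a core of order $h$ at $v$ with the colors $c_0,\dots,c_h$. A color $c$ belongs to at most $100|U_c|$ requests, so the requests are $O(\rho)$-sparse. Realize them by Lemma \ref{lem:embed}, avoiding $X$, all edges chosen so far, and the sets $U_c$. Then add the new vertices to the corresponding sets $U_c$.

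Each token gives one strand to each of its neighbors. Writing $\sim$ for the new vertices of a connector still to be chosen, their initial states are
\[
c_0:\quad Av B\sim\ov{B_1}\,\ov{A_1}\sim\dots\sim\ov{B_h}\,\ov{A_h},
\qquad\qquad c_j:\quad AB_j\sim\ov B\,\ov{A_j}\quad(1\le j\le h).
\]
These use every edge of the core once. In this state we say that the token is \emph{sent} to $c_0$.

Fix $j\ge1$. Write the strand of $c_0$ as $AvM\ov{A_j}M'$, where $M$ begins with $B$ and ends with $\ov{B_j}$. Write the strand of $c_j$ as $AM_j\ov{A_j}$, where $M_j$ begins with $B_j$ and ends with $\ov B$. To send the token to $c_j$, replace these two strands by
\[
c_0:\quad A\,\ov M\,\ov{A_j}\,M',\qquad\qquad c_j:\quad Av\,\ov{M_j}\,\ov{A_j}.
\]
Color $c_0$ has given up the edges of $AvB$ and $A_jB_j$, and has received those of $AB_j$ and $A_jB$. Color $c_j$ has done the opposite. So the total edge set and all ends are unchanged. The only change in the vertex sets is that $v$ has moved from $c_0$ to $c_j$.

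\medskip\noindent\textbf{Step 4: linking the strands.}\, Each color has $O(\rho n)$ strands. It has at least $\rho n$ of them, since each $v\in Y_c$ contributes one. Each face is an end of $O(\rho np)$ strands. Order the strands of each color at random, and let $S_c$ be the first end of the first strand and $S_c'$ the last end of the last. A given face occurs $O(1)$ times in expectation among these tuples, and the colors are independent. By Chernoff's bound we may assume (ii).

Request a connector from each strand to the next one of the same color, and also the connectors needed in Step 3, each with the color of its strand. Within a color, the ends of these requests are pairwise disjoint. The requests are $O(\rho)$-sparse, because the tuples of a core lie in its edges and the union of the cores is $O(\rho)$-bounded. Realize them by Lemma \ref{lem:embed}, avoiding $X$, all earlier edges and the sets $U_c$, and add the new vertices to $U_c$.

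Let $G^*$ consist of $G_0$ and all the cores and connectors. Both $G^*$ and $(U_c)$ are $O(\rho)$-bounded. Once we decide which trails are on and where each token is sent, color $c$ forms a walk $W_c$ from $S_c$ to $S_c'$. If exactly the trails of $\cF_L$ are on, then these walks partition $G^*\cup L$, wherever the tokens are sent.

By construction, each pair $(c,v)$ is of exactly one of three types.
\begin{itemize}
\item The color $c$ is a port of $v$. Then $W_c$ visits $v$ once for each token of $v$ sent to $c$. There is at most one further visit, and it can occur only if the port is flexible and $v\notin Y_c$.
\item The walk $W_c$ visits $v$ exactly once in every state, and $c$ is not a port of $v$. Let $\pi_v$ be the number of such colors for $v$.
\item The walk $W_c$ never visits $v$, and $c$ is not a port of $v$. Let $V_c$ be the set of such vertices for $c$.
\end{itemize}
The vertices of $S_c$ and $S_c'$ are of the second type.

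\medskip\noindent\textbf{Step 5: proof of (i).}\, We have $V\setminus V_c\subset U_c$, and $\pi_v\le\deg_{G^*}(v)=O(\rho T)$. As $v$ has $4m_v-q_v$ ports,
\[
t(v)=T-\pi_v-4m_v+q_v=T-(\pi_v+a_v+3m_v)-\lfloor\deg_X(v)/k\rfloor.
\]
In particular $t(v)=(1-O(\rho))T$. With $\cF_\emptyset$ on, the walks partition $G^*$ and visit $v$ exactly $\pi_v+a_v+3m_v$ times. Every visit outside the ends lies in $k$ edges, and by (ii) only $O(\eta T)$ visits are in the ends. So $\deg_{G^*}(v)=k(\pi_v+a_v+3m_v)+O(\eta T)$. Since $\deg_H(v)=kT$, we get $\deg_{H'}(v)=kt(v)+O(\eta T)$.

\medskip\noindent\textbf{Step 6: proof of (iii).}\, Let $L$ be the set of edges of $X$ not used by the $P_c$. With $\cF_\emptyset$ on, the concatenations of $W_c$ and $P_c$ are closed trails which partition $H\setminus L$. Hence $H\setminus L$ is divisible, and so is $L$. Now let exactly the trails of $\cF_L$ be on. We obtain $T$ closed trails which partition $H$.

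Fix $v$. Since $\deg_H(v)=kT$, these closed trails visit $v$ exactly $T$ times in total. Each color which is not a port of $v$ visits it exactly once. So the number of visits made by the ports equals the number of ports. The tokens account for $3m_v$ of these visits. Apart from tokens, a fixed port makes no visit, and a flexible port makes at most one. Therefore exactly $3m_v$ ports make no visit apart from tokens, namely the $3m_v-q_v$ fixed ports and $q_v$ flexible ones. By $(*)$, we can send one token to each of them.

Doing so affects no other vertex, so we can do it for every $v$. Each of the $T$ closed trails then visits every vertex exactly once, and is a tight Hamilton cycle.
\end{proof}

\section{Completing the decomposition}\label{sec:decomp}

It remains to find the paths in Proposition \ref{prop:absorber}(iii). The absorber has disturbed the degrees by a factor $1+O(\rho)$, which is more than the reserves can handle. So we first correct this with edge weights, using the following observation. We write $\|\cdot\|$ for the maximum norm.

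\begin{lemma}\label{lem:inverse}
Let $G$ be a subgraph of an $(\epsilon,p)$-uniform $k$-graph on $V$, and let $\gamma\ge\epsilon\ge1/n$. For $a:V\to\mathbb R$ and a $k$-set $e$, put
\[
a^*(e)=\frac1d\Big(\sum_{u\in e}a(u)-\frac{k-1}n\sum_{u\in V}a(u)\Big).
\]
Then $|a^*(e)|\le2k\|a\|/d$. If $\deg_G(v)\ge(1-\gamma)d$, then $\sum_{e\in G,\,e\ni v}a^*(e)=a(v)+O(\gamma)\|a\|$.
\end{lemma}

\begin{proof}
The first claim is clear. By \eqref{eq:degrees}, the sum over all edges of the host through $v$ is $a(v)+O(\epsilon)\|a\|$. Only $O(\gamma d)$ of these edges are missing from $G$.
\end{proof}

Let $H_c=H'[V_c]$. By Proposition \ref{prop:absorber}(i) and \eqref{eq:degrees}, every vertex of $V_c$ has degree $(1+O(\rho))d$ in $H_c$, and every face in $V_c$ lies in $(1+O(\rho))np$ edges of $H_c$. Also, each $e\in H'$ belongs to $t(e)=(1-O(\rho))T$ of the $H_c$.

\begin{lemma}\label{lem:weights}
There are weights $w(c,e)=(1+O(\rho))/T$, for $e\in H_c$, such that $\sum_cw(c,e)=1$ for every $e\in H'$, and $\sum_{e\ni v}w(c,e)=k+O(\eta)$ for every $c$ and $v\in V_c$.
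\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the space of families $a=(a_c)$ of real functions on $V$ such that $a_c$ vanishes outside $V_c$ and $\sum_ca_c=0$. For $e\in H_c$ and $v\in V_c$, define
\[
\Phi a(c,e)=a_c^*(e)-\frac1{t(e)}\sum_{c':\,e\in H_{c'}}a_{c'}^*(e),
\qquad(\Psi a)_c(v)=\sum_{e\in H_c,\,e\ni v}\Phi a(c,e).
\]
For each $e$ we have $\sum_c\Phi a(c,e)=0$, so $\Psi$ maps $\mathcal Z$ to itself. The sum of $a_{c'}^*(e)$ over all colors is zero, and only $O(\rho T)$ colors are omitted above. Hence the subtracted term is $O(\rho)\|a\|/d$. Lemma \ref{lem:inverse} now gives $\|\Psi a-a\|=O(\rho)\|a\|\le\|a\|/2$. So $\Psi$ is invertible on $\mathcal Z$, and its inverse has norm at most 2.

For $v\in V_c$, put
\[
b_c(v)=\frac{\deg_{H'}(v)}{t(v)}-\sum_{e\in H_c,\,e\ni v}\frac1{t(e)}.
\]
Then $b\in\mathcal Z$ and $\|b\|=O(\rho)$. Take $w(c,e)=1/t(e)+\Phi\Psi^{-1}b(c,e)$. Its sum at $(c,v)$ is $\deg_{H'}(v)/t(v)=k+O(\eta)$, and the other two properties are immediate.
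\end{proof}

\begin{lemma}\label{lem:paths}
There are edge-disjoint colored paths in $H'$ such that those of color $c$ are vertex-disjoint and lie in $V_c$, and the following hold.
\begin{description}
\item[(i)] The uncovered edges of $H'$ form an $O(\eta)$-bounded $k$-graph, and each face is an end of $O(\eta np)$ paths.
\item[(ii)] Each color $c$ has $O(\eta n)$ paths, and they miss $O(\eta n)$ vertices of $V_c$. Each vertex $v$ is missed by $O(\eta T)$ of the colors with $v\in V_c$.
\end{description}
\end{lemma}

\begin{proof}
Let $\ell=1/\eta$ and $\theta=(1-K\eta)/\ell$, where $K=K(k)$ is large. For a face $S\subset V_c$, put $w(c,S)=\sum_{e\supset S}w(c,e)=\Theta(np/T)$. Consider a walk $P=v_1\dots v_{\ell+k-1}$ in $H_c$, with edges $e_1,\dots,e_\ell$, and let $S_i=\{v_{i+1},\dots,v_{i+k-1}\}$. Give it the weight
\[
x(c,P)=\frac\theta{k!}\cdot\frac{\prod_{i=1}^{\ell}w(c,e_i)}{\prod_{i=1}^{\ell-1}w(c,S_i)}.
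\]
Summing out vertices from both ends shows that the walks of color $c$ whose $i$-th edge is a given ordering of $e$ have total weight $\theta w(c,e)/k!$. Conditioned on this ordered edge, a walk sampled in proportion to $x$ grows outwards by steps in which each possible next vertex has probability $O(1/(np))$. In particular it is a path with probability $1-o(1)$, and we discard the walks which are not paths. For each position, we conclude that:
\begin{itemize}
\item the paths of all colors with a given edge of $H'$ in that position have weight $(1-o(1))\theta$;
\item the paths of color $c$ with a given vertex of $V_c$ in that position have weight $(1+O(\eta))\theta$.
\end{itemize}

Form an auxiliary hypergraph whose vertices are the edges of $H'$ and the pairs $(c,v)$ with $v\in V_c$. A path $P$ of color $c$ gives an edge of weight $x(c,P)$, consisting of the $\ell$ edges of $P$ and the $\ell+k-1$ pairs $(c,v)$ with $v\in P$. By the choice of $K$, the total weight at every auxiliary vertex is at most 1.

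The weight through two edges of $H'$ is $O(\ell^2/(np))$, because after conditioning on one of them, some step must hit a vertex of the other. The same bound holds for two pairs $(c,u),(c,v)$, since the edges containing both $u$ and $v$ have total $w(c,\cdot)$-weight $O(1/n)$. The weight through an edge and a pair is $O(1/T)$, and no path contains pairs of different colors. All these bounds are below $n^{-1/2}$. The number of auxiliary edges, and the reciprocals of their weights, are at most $n^{O(\ell)}$.

Apply Fact \ref{fact:nibble} with the following sets of colored paths.
\begin{itemize}
\item For each face $S$ and each $i$, those whose $i$-th edge contains $S$. Their weight is $(1-o(1))\theta$ times the number of edges of $H'$ containing $S$.
\item For each color $c$, those of color $c$. Their weight is $(1+O(\eta))\theta|V_c|$.
\item For each vertex $v$ and each $i$, those whose $i$-th vertex is $v$. Their weight is $(1+O(\eta))\theta t(v)$.
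\end{itemize}
All these weights are $\Omega(\eta np)$, and so exceed $n^{1/2}$. The matching is a family of paths with the required disjointness. Since $\ell\theta=1-O(\eta)$, summing over positions gives the bounds on uncovered edges and missed vertices. The bound on the ends comes from $i=1$ and $i=\ell$ in the first item, and the bound on the number of paths comes from the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the absorber from Proposition \ref{prop:absorber} and the paths from Lemma \ref{lem:paths}. Call a realization of a request with color $c$ allowed if its edges lie in $X$ and its new vertices lie in $Y_c$. By (R1) and (R2), choosing the new vertices one at a time shows that an $\Omega_\rho(1)$-fraction of the realizations of any spoke or connector is allowed. As $\eta$ is small in terms of $\rho$, the following three steps are possible.

First, apply Lemma \ref{lem:color} to the uncovered edges of $H'$, allowing the color $c$ for $e$ when $e\subset Y_c$. By (R2) we may take $\beta=\rho^k$. Let $U_c\subset Y_c$ be the union of the edges which receive color $c$. This family is $O_\rho(\eta)$-bounded.

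Second, for every color $c$ and every missed vertex $v\in V_c$, request a spoke at $v$ with color $c$. These requests are $O(\eta)$-sparse. Lemma \ref{lem:embed} realizes them by distinct allowed spokes which avoid the sets $U_c$. Add their new vertices to $U_c$.

Regard the edges from the first two steps as paths, by ordering each arbitrarily. Now each color has $O_\rho(\eta n)$ vertex-disjoint paths, which lie in $V_c\cup Y_c$ and cover $V_c$. The paths of all colors are edge-disjoint and cover $H'$, and each face is an end of $O_\rho(\eta np)$ of them.

Third, list the paths of color $c$ in any order. Request connectors of color $c$ from $S_c'$ to the first path, from each path to the next, and from the last path to $S_c$. By Proposition \ref{prop:absorber}(ii), these requests are $O_\rho(\eta)$-sparse. Lemma \ref{lem:embed} realizes them by allowed connectors which avoid the spokes and the sets $U_c$.

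Concatenation gives paths $P_1,\dots,P_T$ as in Proposition \ref{prop:absorber}(iii), and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:complete}]
The $k$-graph $K_n^{(k)}$ is $(\epsilon_0,1)$-uniform for large $n$. Its degree is $\binom{n-1}{k-1}=\frac kn\binom nk$, which is a multiple of $k$ exactly when $n\mid\binom nk$. This proves the second statement.

For the first, let $g=\gcd(n,k)$. A tight Hamilton cycle splits into $g$ wreaths, each regular of degree $k/g$. Also $k/g$ divides $\binom{n-1}{k-1}$, because $\frac ng\binom{n-1}{k-1}=\frac kg\binom nk$. So we can make the degree a multiple of $k$ by deleting fewer than $g$ of the wreaths of one tight Hamilton cycle. The remainder is still $(\epsilon_0,1)$-uniform. Decompose it by Theorem \ref{thm:main}, and split every cycle into wreaths.
\end{proof}

\section{Irregular hypergraphs}\label{sec:irregular}

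Theorems \ref{thm:approx} and \ref{thm:random} both follow by passing to a regular subgraph.

\begin{lemma}\label{lem:regular}
For every $k\ge3$ there are $\alpha\in(0,1/2)$ and $C>0$ such that the following holds for large $n$. Let $H$ be $(\alpha,p)$-uniform, with $np^k\ge C\log n$. Let $r$ be a multiple of $k$, and put $s(v)=\deg_H(v)-r$. Suppose that $0\le s(v)\le\alpha d$ for all $v$, and that
\[
\sum_v|s(v)-m|\le\alpha nm\qquad\text{for some $m$ with } np\le m\le\alpha d.
\]
Then $H$ has $r/k$ edge-disjoint tight Hamilton cycles.
\end{lemma}

\begin{proof}
Let $\theta=\epsilon_0/(4k)$, with $\epsilon_0$ from Theorem \ref{thm:main}. Take $\alpha$ small and then $C$ large. Keep each edge of $H$ with probability $\theta$, to form $G$. By Chernoff's bound we may assume that $G$ is $(2\alpha,\theta p)$-uniform, and that $|N(\cA)\cap N_G(S)|\le2\theta np^{|\cA|}$ whenever $S\in\cA$ and $|\cA|\le k$. Then deleting any subgraph of $G$ from $H$ leaves an $(\epsilon_0,p)$-uniform $k$-graph. By Theorem \ref{thm:main}, it suffices to find a subgraph of $G$ with degrees $s(v)$. Note that $k$ divides $\sum_vs(v)$.

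Let $Z=\{v:|s(v)-m|>\sqrt\alpha\,m\}$ and $W=V\setminus Z$. Then $|Z|\le\sqrt\alpha\,n$ and $\sum_{v\in Z}s(v)\le2\sqrt\alpha\,nm$. For each $v\in Z$, greedily choose $s(v)$ edges of $G$ which contain $v$ and otherwise lie in $W$. In doing so, avoid the vertices of $W$ which are already in at least $\alpha^{1/4}m$ chosen edges. At any time $O(\alpha^{1/4}n)$ vertices are forbidden. By \eqref{eq:degrees}, they block $O(\alpha^{1/4}d)$ of the $\Omega(d)$ edges of $G$ at $v$, so we never get stuck. It remains to find a subgraph of $G[W]$ with certain degrees $s'(v)=(1+O(\alpha^{1/4}))m$, whose sum is a multiple of $k$.

The degrees of $G[W]$ are $(1+O(\sqrt\alpha))\theta d$. Apply Lemma \ref{lem:inverse} with $G$ as the host, so that $\theta d$ replaces $d$. It shows that on functions supported on $W$, the map which takes $a$ to the weighted degrees of $a^*$ in $G[W]$ is within $1/2$ of the identity in norm. So we can correct the constant weighting $m/(\theta d)$ to obtain weights
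\[
y(e)=(1+O(\alpha^{1/4}))\frac m{\theta d}\le\frac12
\]
on $G[W]$ whose weighted degrees are exactly $s'(v)$.

Put each $e\in G[W]$ into $R$ with probability $y(e)$, and let a uniformly random vertex of $e$ be its \emph{owner}, all independently. For distinct $u,v\in W$, an \emph{option} for $(u,v)$ is a face $S\subset W\setminus\{u,v\}$ such that $S+u$ is in $R$ and owned by $u$, while $S+v$ is in $G\setminus R$ and owned by $v$. Uniformity gives $\Omega(n^{k-1}p^2)$ faces $S$ with $S+u,S+v\in G$, and only $O(|Z|n^{k-2}p^2)$ of them meet $Z$. The others are options independently, each with probability $\Omega(m/d)$. By Chernoff's bound, for some $E=\Theta(\sqrt{m\log n})$ we may assume that:
\begin{itemize}
\item $|\deg_R(v)-s'(v)|\le E$ for all $v\in W$, and $\big||R|-\frac1k\sum_vs'(v)\big|\le\sqrt n\,E$;
\item every pair $(u,v)$ has $\Omega(pm)$ options.
\end{itemize}
Since $m\ge np$, we have $pm/E=\Omega(\sqrt{np^3/\log n})=\Omega(\sqrt C)$.

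Add or delete at most $\sqrt n\,E$ edges of $G[W]$ so that $|R|=\frac1k\sum_vs'(v)$. We can do this greedily, with no vertex in more than $E+1$ of the changed edges, since only $O(\sqrt n)$ vertices ever need to be avoided. Now, as long as some $u$ has too large a degree, some $v$ has too small a degree. Take an option $S$ for $(u,v)$, and replace $S+u$ by $S+v$ in $R$. This moves the degrees of $u$ and $v$ towards their targets, and changes no other degree. Each vertex plays the role of $u$ or $v$ only $O(E)$ times. Such a replacement changes only edges owned by its own $u$ and $v$, so any given pair loses $O(E)$ options in total. For large $C$ an option is therefore always available, and the process ends with the required degrees.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
By \eqref{eq:degrees}, all degrees are $(1\pm K_0\epsilon)d$ for some $K_0=K_0(k)\ge1$. We may assume that $\epsilon\le\alpha^2/(4K_0)$, since otherwise the claim is trivial for large $K$. Let $r$ be the largest multiple of $k$ not exceeding $(1-K_0\epsilon/\alpha)d$, and put $m=d-r$. Then $|s(v)-m|\le\alpha m$ for all $v$, and $np\le d/(\alpha n)\le m\le\alpha d/2$. Lemma \ref{lem:regular} gives $r/k$ cycles, which miss an $O(\epsilon/\alpha)$-fraction of the edges.
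\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Let $\mu=\binom{n-1}{k-1}p$, $r=k\lfloor\delta/k\rfloor$ and $m=\mu-r$. By Chernoff's bound, \whp\ $H_{n,p;k}$ is $(\alpha,p)$-uniform and all degrees are $\mu+O(\sqrt{\mu\log n})$. Then $m$ and all $s(v)$ are $o(d)$.

Fix a large constant $\lambda$. By Markov's inequality, with probability at least $1-1/\lambda$ we have
\[
\sum_v|s(v)-m|=\sum_v|\deg(v)-\mu|\le\lambda n\sqrt\mu.
\]
The degrees of any fixed number of vertices, suitably normalized, converge to independent normal variables. Indeed, each has variance $\mu(1-p)$, while the edges containing two of the vertices contribute variance $o(\mu)$. As $p$ is bounded away from 1, it follows that \whp\ $\delta\le\mu-\lambda\sqrt\mu/\alpha$. Hence $m\ge\lambda\sqrt\mu/\alpha\ge np$. So Lemma \ref{lem:regular} applies with probability at least $1-1/\lambda-o(1)$, and $\lambda$ was arbitrary.
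\end{proof}

\section{Concluding remarks}

The hypothesis $np^k\ge C\log n$ covers, up to the constant, the whole range in which random $k$-graphs are $(\epsilon_0,p)$-uniform. However, a tight Hamilton cycle already appears in $H_{n,p;k}$ when $p$ is of order $1/n$ \cite{DF}. We have not been able to extend Theorem \ref{thm:random} to such sparse hypergraphs, where most $k$-sets have no cone. It is natural to ask whether its conclusion holds once $np\ge C\log n$, and whether almost all edges can be packed as soon as $np\to\infty$.

Corollary \ref{cor:complete} requires $n$ to be large in terms of $k$, and it does not settle the two conjectures for smaller $n$. Finally, the results of \cite{JKS,CGL} apply to regular hypergraphs of large minimum codegree, which need not be uniform. It would be interesting to find the codegree which forces a regular $k$-graph, with degree divisible by $k$, to decompose into tight Hamilton cycles.

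\begin{thebibliography}{99}\small
\bibitem{BS} R. Bailey and B. Stevens, Hamiltonian decompositions of complete $k$-uniform hypergraphs, \emph{Discrete Math.} 310 (2010), 3088--3095.
\bibitem{BF} D. Bal and A. Frieze, Packing tight Hamilton cycles in uniform hypergraphs, \emph{SIAM J. Discrete Math.} 26 (2012), 435--451.
\bibitem{Bar} Zs. Baranyai, On the factorization of the complete uniform hypergraph, in \emph{Infinite and Finite Sets I}, North-Holland, 1975.
\bibitem{CGL} Y. Cheng, S. Glock and A. Lane, On the factorization of Dirac hypergraphs, arXiv:2611.27781.
\bibitem{DP} M. Delcourt and L. Postle, Refined absorption: a new proof of the existence conjecture, preprint, 2024.
\bibitem{DF} A. Dudek and A. Frieze, Tight Hamilton cycles in random uniform hypergraphs, \emph{Random Structures Algorithms} 42 (2013), 374--385.
\bibitem{EGJ} S. Ehard, S. Glock and F. Joos, Pseudorandom hypergraph matchings, \emph{Combin. Probab. Comput.} 29 (2020), 868--885.
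\bibitem{EJ} S. Ehard and F. Joos, Decompositions of quasirandom hypergraphs into hypergraphs of bounded degree, arXiv:2011.05359.
\bibitem{FK} A. Frieze and M. Krivelevich, Packing Hamilton cycles in random and pseudo-random hypergraphs, \emph{Random Structures Algorithms} 41 (2012), 1--22.
\bibitem{FKL} A. Frieze, M. Krivelevich and P.-S. Loh, Packing tight Hamilton cycles in 3-uniform hypergraphs, \emph{Random Structures Algorithms} 40 (2012), 269--300.
\bibitem{GJKO} S. Glock, F. Joos, D. K\"uhn and D. Osthus, Euler tours in hypergraphs, \emph{Combinatorica} 40 (2020).
\bibitem{GKLO} S. Glock, D. K\"uhn, A. Lo and D. Osthus, The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$, \emph{Mem. Amer. Math. Soc.} 284 (2023).
\bibitem{GKO} S. Glock, D. K\"uhn and D. Osthus, Extremal aspects of graph and hypergraph decomposition problems, arXiv:2008.00926.
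\bibitem{JK} F. Joos and M. K\"uhn, Fractional cycle decompositions in hypergraphs, arXiv:2101.05526.
\bibitem{JKS} F. Joos, M. K\"uhn and B. Sch\"ulke, Decomposing hypergraphs into cycle factors, arXiv:2104.06333.
\bibitem{Kat} G. O. H. Katona, R\'enyi and the combinatorial search problems, \emph{Studia Sci. Math. Hungar.} 26 (1991).
\bibitem{Kee} P. Keevash, A short proof of the existence of designs, preprint, 2024.
\bibitem{KKO} F. Knox, D. K\"uhn and D. Osthus, Edge-disjoint Hamilton cycles in random graphs, \emph{Random Structures Algorithms} 46 (2015), 397--445.
\bibitem{KS} M. Krivelevich and W. Samotij, Optimal packings of Hamilton cycles in sparse random graphs, arXiv:1109.5341.
\bibitem{KO} D. K\"uhn and D. Osthus, Hamilton decompositions of regular expanders: applications, \emph{J. Combin. Theory Ser. B} 104 (2014), 1--27.
\bibitem{KO-Berge} D. K\"uhn and D. Osthus, Decompositions of complete uniform hypergraphs into Hamilton Berge cycles, arXiv:1403.7932.
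\bibitem{LPS} A. Lo, S. Piga and N. Sanhueza-Matamala, Cycle decompositions in $k$-uniform hypergraphs, \emph{J. Combin. Theory Ser. B} 167 (2024), 55--103.
\bibitem{Mon} R. Montgomery, Spanning trees in random graphs, \emph{Adv. Math.} 356 (2019).
\bibitem{MPS} R. Montgomery, A. Pokrovskiy and B. Sudakov, A proof of Ringel's conjecture, arXiv:2001.02665.
\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs, \emph{Combin. Probab. Comput.} 15 (2006), 229--251.
\end{thebibliography}

\end{document}
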